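\documentclass[11pt]{amsart}
\usepackage{hyperref}
\usepackage{enumerate}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[]{Zeroes of polynomials with prime inputs over function fields: \\ the sharp rank condition}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper we count the solutions in monic irreducible polynomials of an equation of degree $d$ over $\F_q[t]$, where $q$ is fixed and large. In characteristic greater than $4d^2+d$ we obtain the Hardy-Littlewood formula, with a power saving, as soon as a rank attached to the leading form exceeds $2d$. This bound is best possible. In particular, $2d+1$ prime variables suffice for a general form, and $4d+1$ suffice for every non-singular form.
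\end{abstract}

\maketitle

\section{Introduction}

How many variables does an equation of degree $d$ need before its solutions in primes can be counted? Square root cancellation in the circle method suggests that $2d+1$ should be enough, and for diagonal quadratic equations this is confirmed by L. K. Hua's theorem on five squares of primes. For equations with no special shape the known results are very far from this prediction. The purpose of this paper is to reach it over the ring $\F_q[t]$.

Let $f$ be a form of degree $d \geq 2$ in $n$ variables over a field, and write $\partial_i = \partial/\partial x_i$. Its \emph{Birch rank} \cite{B} is $\mathcal{B}(f) = n - \dim V_f^*$, where
$$
V_f^* = \{ \x \in \mathbb{A}^n : \partial_1 f(\x) = \cdots = \partial_n f(\x) = 0 \},
$$
and we call $f$ non-singular if $V_f^* = \{\mathbf{0}\}$. The \emph{$h$-invariant} of W. M. Schmidt \cite{S} is the least number of reducible forms with sum $f$. We write $\overline{h}(f)$ for its value over the algebraic closure.

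Over the integers, B. Cook and \'{A}. Magyar \cite{CM} counted prime solutions when $\mathcal{B}(f)$ is sufficiently large, and conjectured that a large $h$-invariant would do as well. S. Y. Xiao and S. Yamagishi \cite{XY} proved this for hypersurfaces of degrees $2$ and $3$. The general case follows from the comparison of the two invariants by A. Lampert and T. Ziegler \cite{LaZ}; see also \cite{BL}. What remains is the question of size. For non-singular forms, S. Yamagishi \cite{Y} obtained a bound exponential in $d$. This was lowered to $n \geq 16 d^2 4^d$ by J. Liu and L. Zhao \cite{LZ}, and for large $d$ to $n \geq 24 d^4 2^d$ by Y. Diao and S. Yamagishi \cite{DY}. For quadratic forms, L. Zhao \cite{Z} treated nine variables, B. Green \cite{G} treated general forms in eight, and general forms in seven were treated very recently in \cite{Q7}.

Over $\F_q[t]$ there has been faster progress for variables which are not required to be prime. Building on an idea of T. Pugin \cite{P}, W. Sawin \cite{Sa2} obtained the asymptotic formula in Waring's problem with about $4d$ variables when $q$ and the characteristic are large. M. Hase-Liu \cite{HL2} brought this down to about $2d$. In \cite{HL1} he treated all non-singular forms with $n > 2d(d-1)$, again for large $q$.

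We shall handle general polynomials, prime variables and the bound $2d$ at the same time. Primality depends on the choice of coordinates, and so does the rank that we use. We put $D_i f = x_i \partial_i f$ and define the \emph{toric rank} of $f$ by
$$
\cT(f) = n - \dim V_f^{\dagger}, \qquad V_f^{\dagger} = \{ \x \in \mathbb{A}^n : D_1 f(\x) = \cdots = D_n f(\x) = 0 \}.
$$
We always have $\mathcal{B}(f)/2 \leq \cT(f) \leq \mathcal{B}(f)$, by Lemma \ref{lem rank}.

Let $q$ be a power of the prime $p$. On $K_{\infty} = \F_q(\!(1/t)\!)$ we use the absolute value with $|t| = q$, and the Haar measure for which $\mathbb{T} = \{ |\alpha| < 1 \}$ has measure $1$. We fix a non-trivial additive character $\psi$ of $\F_q$, and let $e(\alpha)$ be its value at the coefficient of $t^{-1}$ in $\alpha$. A \emph{prime} is a monic irreducible polynomial. We put $\Lambda(x) = \deg \pi$ if $x$ is a power of the prime $\pi$, and $\Lambda(x) = 0$ otherwise.

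Let $b \in \F_q[t][x_1, \ldots, x_n]$ have degree $d$ in $\x$ and leading form $f$, and suppose that its coefficients have degree at most $H$. Given $N \geq 1$ and $w \in \F_q[t]$ with $\deg w \leq dN + H$, we define
$$
\mathcal{M}_b(N;w) = \# \{ \x : b(\x) = w, \text{ each } x_i \text{ is a prime of degree } N \}.
$$
We also define
$$
T(\alpha) = \sum_{\x} \Lambda(\x) \, e\big(\alpha (b(\x) - w)\big), \qquad \Lambda(\x) = \Lambda(x_1) \cdots \Lambda(x_n).
$$
Here, and in every sum weighted by $\Lambda(\x)$, each $x_i$ runs over the monic polynomials of degree $N$. Orthogonality gives
\begin{equation}
\label{orthogonality}
\sum_{b(\x) = w} \Lambda(\x) = \int_{\mathbb{T}} T(\alpha) \, d\alpha,
\end{equation}
and our main result comes from evaluating this integral.

\begin{thm}
\label{main}
Let $n, d \geq 2$. There exist $q_0 = q_0(n,d)$ and $\delta = \delta(d) > 0$ with the following property. Let $q > q_0$, let $b$ and $f$ be as above, and suppose that either
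\begin{enumerate}[(i)]
\item $p > 4d^2 + d$ and $\cT(f) > 2d$, or
\item $p > d$ and $\cT(f) > 6d$.
\end{enumerate}
Then, uniformly for $\deg w \leq dN + H$, we have
$$
\mathcal{M}_b(N;w) = \mathfrak{S}(w) \, \mathfrak{J}(w/t^{dN}) \, \frac{q^{(n-d)N}}{N^n} + O_{b,q,H}\big( q^{(n-d-\delta)N} \big).
$$
\end{thm}

The singular series $\mathfrak{S}$ and the singular integral $\mathfrak{J}$ are defined in (\ref{def S J}), and both are bounded. We show that $\mathfrak{S}(w) > 0$ if $b(\x) = w$ has a non-singular solution in $\pi$-adic units for every prime $\pi$. We also show that $\mathfrak{J}(\xi) > 0$ if $f(\x) = \xi$ has a non-singular solution in $(1 + \mathbb{T})^n$. If $f$ has coefficients in $\F_q$, then $\mathfrak{S}(w) \geq 1/2$ for all $w$.

The condition $\cT(f) > 2d$ cannot be weakened. The form
$$
x_1^d + \cdots + x_d^d - x_{d+1}^d - \cdots - x_{2d}^d
$$
has toric rank $2d$, and it has $\gg q^{dN}/N^d$ prime zeroes of degree $N$ with $x_i = x_{d+i}$ for all $i \leq d$. A formula of the above shape would allow only $O(q^{dN}/N^{2d})$.

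D. Kazhdan, A. Lampert and A. Polishchuk \cite{KLP} proved that $\overline{h}(f) \leq (d-1) \mathcal{B}(f)$ when $p \nmid d$. Combining this with Lemma \ref{lem rank}, we can express Theorem \ref{main} in terms of the familiar invariants.

\begin{cor}
\label{main cor}
Let $p > 4d^2 + d$ and $q > q_0(n,d)$. The formula of Theorem \ref{main} holds in each of the following cases.
\begin{enumerate}[(a)]
\item $n \geq 2d+1$, and the restriction of $f$ to every non-zero coordinate subspace is non-singular.
\item $\mathcal{B}(f) \geq 4d+1$, for example if $f$ is non-singular and $n \geq 4d+1$.
\item $\overline{h}(f) > 4d(d-1)$.
\end{enumerate}
\end{cor}

The forms in (a) make up a non-empty Zariski open set. For $d = 2$ they are the quadratic forms in five or more variables whose principal minors are non-zero. Part (c) is a function field version of the conjecture of Cook and Magyar for hypersurfaces, with a bound quadratic in $d$. We stress that our method needs $q$ to be large, and that it proves nothing over $\mathbb{Z}$.

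As in \cite{P, Sa2}, we regard $T(\alpha)$ as a complete exponential sum over $\F_q$. As in \cite{Sa1}, we handle $\Lambda$ by using the roots of the $x_i$ as coordinates. The sum is then controlled by the codimension $c_N(\alpha)$ of a critical locus in which the roots are allowed to move. Our lower bound for an individual $c_N(\alpha)$ is weak. The main point is that a $D$-dimensional family of $\alpha$ always has a member with $c_N(\alpha)$ at least about $\cT(f) D/d$. We prove this by degenerating the $t$-line into two lines, together with the family and the roots. Weighted degenerations were applied to a single $\alpha$ in \cite{HL1}. The idea of counting the $\alpha$ according to the codimension of a singular locus appears, for diagonal forms, in \cite{HL2}.

The paper is arranged as follows. Section \ref{sec rank} contains the basic facts about the toric rank and the critical locus. In Section \ref{sec degen} we carry out the degeneration. Section \ref{sec tech} supplies the estimates which rest on \'{e}tale cohomology. The minor arcs are treated in Section \ref{sec minor} and the major arcs in Section \ref{sec major}.

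\section{Properties of the toric rank}
\label{sec rank}

We write $P_j$ for the space of polynomials in $t$ of degree at most $j$, and $P_j^*$ for its dual. The coordinates of $\alpha \in P_j^*$ are $\alpha_s = \alpha(t^s)$. In this section and the next, $\Bbbk$ is an algebraically closed field of characteristic $p$, and $f \in \Bbbk[t][\x]$ is a form of degree $d$ with coefficients in $P_H$. We put $M = dN + H$ throughout the paper.

We use two standard facts about closed cones.
\begin{enumerate}
\item[(C1)] If $X$ is a closed cone in a vector space $V$ and $U \subseteq V$ is a subspace, then $\operatorname{codim}_V X \geq \operatorname{codim}_U (X \cap U)$.
\item[(C2)] In a closed family of cones, the dimension of the fibre is upper semicontinuous.
\end{enumerate}

\begin{lem}
\label{lem rank}
We have $\mathcal{B}(f)/2 \leq \cT(f) \leq \mathcal{B}(f)$. The form $f|_{x_i = 0}$ in $n-1$ variables has toric rank at least $\cT(f) - 1$. If the restriction of $f$ to every non-zero coordinate subspace is non-singular, then $\cT(f) = n$.
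\end{lem}

\begin{proof}
The cone $V_f^{\dagger}$ contains $V_f^*$. It is the union, over $I \subseteq \{1, \ldots, n\}$, of the cones
$$
V_I = \{ \x : x_i = 0 \ (i \in I), \ \partial_i f(\x) = 0 \ (i \notin I) \}.
$$
We have $\dim V_I \leq n - |I|$. Imposing $|I|$ more homogeneous equations on $V_I$ takes us into $V_f^*$, so also $\dim V_I \leq \dim V_f^* + |I|$. Adding the two bounds gives the first assertion. The second holds because the cone attached to $f|_{x_i=0}$ is $V_f^{\dagger} \cap \{x_i = 0\}$. In the third case every $V_I$ is $\{\mathbf{0}\}$.
\end{proof}

\begin{lem}
\label{lem special}
For all but finitely many $\theta \in \Bbbk$ we have $\cT(f|_{t = \theta}) \geq \cT(f)$. The set of $\x \in P_j^n$ with $D_1 f(\x) = \cdots = D_n f(\x) = 0$ has codimension at least $(j+1) \cT(f)$.
\end{lem}

\begin{proof}
The first assertion follows from (C2). For the second, identify $P_j^n$ with $(\Bbbk^n)^{j+1}$ by evaluating at $j+1$ such points $\theta$.
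\end{proof}

\begin{defn}
\label{def crit}
Let $\alpha \in P_M^*$ and let $\Phi \subseteq \Bbbk$ be finite. The \emph{critical locus} $\Sigma_N(f, \Phi; \alpha)$ is the set of $\x \in P_N^n$ such that, for every $i$,
$$
\alpha( D_i f(\x) ) = 0, \quad \text{and} \quad \alpha\Big( \frac{D_i f(\x)}{t-a} \Big) = 0 \ \text{ whenever } a \in \Bbbk \setminus \Phi \text{ and } x_i(a) = 0.
$$
We denote its codimension in $P_N^n$ by $c_N(f, \Phi; \alpha)$.
\end{defn}

We drop $f$ and $\Phi$ from the notation when they are understood. The conditions say that $\alpha(f(\x))$ is stationary when one $x_i$ is rescaled, or when one of its roots outside $\Phi$ is moved. Only $\Phi = \emptyset$ is needed after Section \ref{sec degen}. If $j \leq N$, then $c_j(\alpha)$ refers to the restriction of $\alpha$ to $P_{dj+H}$.

We shall need to move a point $\theta \in \Bbbk$ to infinity. For $y \in P_j$ put $y^{\sharp} = t^j y(\theta + 1/t) \in P_j$. Let $f^{\sharp}$ be obtained by applying this to the coefficients of $f$, viewed in $P_H$, so that the coefficient of $t^H$ in $f^{\sharp}$ is $f|_{t=\theta}$. Define $\alpha^{\sharp}$ by $\alpha^{\sharp}(y^{\sharp}) = \alpha(y)$, and put
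$$
\Phi^{\sharp} = \{0\} \cup \{ 1/(a - \theta) : a \in \Phi, \ a \neq \theta \}.
$$

\begin{lem}
\label{lem basic}
The loci $\Sigma_N(\alpha)$ form a closed family of cones, so that $\{ \alpha : c_N(\alpha) \leq \gamma \}$ is closed for every $\gamma$. These sets are compatible with extension of $\Bbbk$. Moreover
$$
c_N(\alpha) \geq c_j(\alpha) \quad (j \leq N), \qquad c_N(f, \Phi; \alpha) \geq c_N(f^{\sharp}, \Phi^{\sharp}; \alpha^{\sharp}).
$$
\end{lem}

\begin{proof}
Let $u = D_i f(\x)$. Then
$$
\eta(a) = \alpha\Big( \frac{u(t) - u(a)}{t-a} \Big) \prod_{a' \in \Phi} (a - a')
$$
is a polynomial in $a$ whose coefficients are polynomials in $\x$ and $\alpha$. The second condition of Definition \ref{def crit} holds if $x_i = 0$. If $x_i \neq 0$, it says that $x_i$ divides $\eta(t)^N$. This is a closed condition on the set $x_i \neq 0$, because multiplication by $x_i$ is injective there. The first two assertions now follow from (C2).

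We have $\Sigma_N(\alpha) \cap P_j^n = \Sigma_j(\alpha)$, so the first inequality follows from (C1). For the second, let $\x \in \Sigma_N(f, \Phi; \alpha)$ and let $a' \notin \Phi^{\sharp}$ be a root of $x_i^{\sharp}$. Then $a = \theta + 1/a'$ is a root of $x_i$ outside $\Phi$. Hence $\alpha$ kills $y = u + (a - \theta) u/(t-a)$, and we have $y^{\sharp} = -a' u^{\sharp}/(t - a')$. Thus $\x^{\sharp} \in \Sigma_N(f^{\sharp}, \Phi^{\sharp}; \alpha^{\sharp})$.
\end{proof}

The next lemma plays the part of Weyl's inequality.

\begin{lem}
\label{lem weyl}
Let $\Phi = \emptyset$ and $\alpha \in P_M^*$. Let $j \geq 1$, put $\ell = dj + H$, and suppose that $N - j \geq 3\ell + d$. Then either $c_N(\alpha) \geq (j+1) \cT(f)$, or there is a non-zero $u \in P_{3\ell}$ with $\alpha(u P_{M - 3\ell}) = 0$.
\end{lem}

\begin{proof}
Put $J = N - j$. For $g \in P_J$, consider the pairing
$$
P_{\ell} \times P_J \rightarrow \Bbbk, \qquad (v,y) \mapsto \alpha(g^{d-1} v y).
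$$

Suppose first that its left kernel is zero for some $g$. This is an open condition, so we may take $g$ squarefree of degree $J$. Then $g$ and the polynomials $g/(t-a)$, with $g(a) = 0$, span $P_J$. If $\z \in P_j^n$ and $g \z \in \Sigma_N(\alpha)$, it follows that each $D_i f(\z)$ lies in the left kernel, and so vanishes. By (C1) and Lemma \ref{lem special}, we get $c_N(\alpha) \geq (j+1) \cT(f)$.

Otherwise, take $g = t^k$ for $0 \leq k \leq J$, and let $v_k \neq 0$ be in the left kernel. Write $v_k$ as a power of $t$ times a polynomial $v_k'$ with $v_k'(0) \neq 0$. The linear recurrence with characteristic polynomial $v_k'$ can be run in both directions. Hence, on the interval
$$
(d-1)k + \ell \leq s \leq (d-1)k + J,
$$
the sequence $\alpha_s$ agrees with a sequence indexed by $\mathbb{Z}$ which satisfies this recurrence. Consecutive intervals share at least $2\ell$ integers, and the difference of the two sequences satisfies a reversible recurrence of order at most $2\ell$. So all these sequences are equal. The intervals cover $\ell \leq s \leq dJ = M - \ell$, and we may take $u = t^{\ell} v_0'$.
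\end{proof}

\section{Degeneration lemmas}
\label{sec degen}

The aim of this section is the following bound.

\begin{prop}
\label{prop dim}
Let $m \geq 1$ and $p > dm$. If $W \subseteq P_M^*$ is closed and irreducible, then a general $\alpha \in W$ satisfies
$$
c_N(\alpha) \geq \frac{m}{m+2} \cdot \frac{\cT(f)}{d} \, \dim W - O(1),
$$
where the implicit constant depends only on $n$, $d$, $m$ and $H$.
\end{prop}

Let $\mathbb{K}$ be an algebraic closure of the field of formal Laurent series over $\Bbbk$. It is a valued field with residue field $\Bbbk$. In this section $|\cdot|$ is its absolute value and a bar denotes reduction. By Lemma \ref{lem basic}, the general value of $c_N$ on $W$ is its maximum on $W(\mathbb{K})$. So it is enough to find one good $\mathbb{K}$-point. We write $F \in \Bbbk[\x]$ for the coefficient of $t^H$ in $f$.

\begin{lem}
\label{lem degen}
Let $0 \leq j < N$ and $M_0 = dj + H$. Let $\epsilon \in \mathbb{K}$ with $0 < |\epsilon| < 1$. Suppose that $\alpha \in P_M^*(\mathbb{K})$ restricts to a point $\alpha^-$ of $P_{M_0}^*(\Bbbk)$, and that $\epsilon^s \alpha_{M_0 + s}$ is integral, with reduction $\beta_s$, for $1 \leq s \leq d(N-j)$.
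\begin{enumerate}[(i)]
\item If $j = N-1$ and $\beta_1 = \cdots = \beta_{d-1} = 0 \neq \beta_d$, then
$$
c_N(\alpha) \geq c_{N-1}(\alpha^-) + \cT(F).
$$
\item If $j \geq 1$, put $m = N - j - 1$ and define $\beta' \in P_{dm}^*$ by $\beta'_s = \beta_{d+s}$. Then
$$
c_N(\alpha) \geq c_{j-1}(\alpha^-) + c_m(F, \{0\}; \beta').
$$
\end{enumerate}
\end{lem}

\begin{proof}
Put $\tau = \epsilon t$. We call $y \in \mathbb{K}[t]$ \emph{$s$-integral} if
\begin{equation}
\label{s-integral}
y = \sum_{l \leq s} y_l t^l + t^s \sum_{l \geq 1} y_{s+l} \tau^l \quad \text{with all } |y_l| \leq 1.
\end{equation}
Equivalently, $y$ has integral coefficients as a polynomial in $t$, and $t^{-s} y$ has integral coefficients as a Laurent polynomial in $\tau$. The two reductions are
$$
y^- = \sum_{l \leq s} \overline{y}_l t^l, \qquad y^+ = \sum_{l \geq 0} \overline{y}_{s+l} \tau^l.
$$
A product of an $s$-integral and an $s'$-integral polynomial is $(s+s')$-integral, and the reductions multiply. Define a functional $\beta$ by $\beta(1) = 0$ and $\beta(\tau^s) = \beta_s$. For every $M_0$-integral $y \in P_M$ we then have
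\begin{equation}
\label{reduce alpha}
\overline{\alpha(y)} = \alpha^-(y^-) + \beta(y^+).
\end{equation}

Let $\x \in \Sigma_N(\alpha)$ have $j$-integral entries, fix $i$, and put $u = D_i f(\x)$. Then $u$ is $M_0$-integral, with $u^- = D_i f(\x^-)$ and $u^+ = D_i F(\x^+)$. We claim that
\begin{align}
\label{rel 1} \alpha^-(u^-) + \beta(u^+) &= 0, \\
\label{rel 2} \alpha^-\big( u^-/(t - a') \big) &= 0 \quad \text{if } a' \in \Bbbk \setminus \Phi, \ x_i^-(a') = 0, \\
\label{rel 3} \beta\big( \tau u^+/(\tau - a') \big) &= 0 \quad \text{if } a' \in \Bbbk, \ x_i^+(a') = 0.
\end{align}
The first relation is (\ref{reduce alpha}) with $y = u$.

For (\ref{rel 2}) we may assume that $x_i^- \neq 0$, since otherwise $u^- = 0$. The roots $a$ of $x_i$ with $|a| \leq 1$ then reduce, with multiplicity, to the roots of $x_i^-$. Choose one with $\overline{a} = a'$, so that $a \notin \Phi$. By Gauss's lemma, $y = u/(t-a)$ is $M_0$-integral, with $y^- = u^-/(t-a')$ and $y^+ = 0$. As $\alpha(y) = 0$, we obtain (\ref{rel 2}).

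For (\ref{rel 3}) we may likewise assume that $x_i^+ \neq 0$. If $a' = 0$ and $x_i^- = 0$, then (\ref{rel 3}) follows from (\ref{rel 1}). In every other case $x_i$ has a root $a$ with
$$
1 < |a| \leq |\epsilon|^{-1}, \qquad \overline{\epsilon a} = a'.
$$
Indeed, as $a$ runs over the roots with $|\epsilon a| \leq 1$, the elements $\overline{\epsilon a}$ run over the roots of $\tau^j x_i^+$. This settles the case $a' \neq 0$. If $a' = 0$, there are at least $j+1$ roots with $|\epsilon a| < 1$, and only $\deg x_i^- \leq j$ of them have $|a| \leq 1$. For such a root $a$, the functional $\alpha$ kills
$$
y = \frac{tu}{t-a} = u + \frac{au}{t-a}.
$$
This polynomial is $M_0$-integral, with $y^- = 0$ and $y^+ = \tau u^+/(\tau - a')$. So (\ref{rel 3}) follows from (\ref{reduce alpha}).

To pass to dimensions we use the following remark. Let $X$ be a closed cone over $\mathbb{K}$ whose integral points all reduce into a closed cone $X_0$ over $\Bbbk$. Then $\dim X \leq \dim X_0$. To see this, choose a subspace over $\Bbbk$ of codimension $\dim X_0$ which meets $X_0$ only at the origin. It also meets $X$ only at the origin, since a non-zero point can be scaled to have non-zero reduction. We apply the remark in the coordinates (\ref{s-integral}) with $s = j$.

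In case (i), let $\z \in \Bbbk^n$ be the coefficient of $\tau$ in $\x^+$, so that $\beta(u^+) = \beta_d D_i F(\z)$. This vanishes if $z_i = 0$. If $z_i \neq 0$, then $x_i^+$ has a root, and it vanishes by (\ref{rel 3}). Hence $\z \in V_F^{\dagger}$, and $\x^- \in \Sigma_{N-1}(\alpha^-)$ by (\ref{rel 1}) and (\ref{rel 2}). This proves (i).

In case (ii), by (C1) we may restrict to the subspace on which the coefficient of $t^j$ in $\x$ is zero. Then $\x^- \in P_{j-1}^n$ and $\x^+ = \tau \z$ with $\z \in P_m^n$, so that $u^+ = \tau^d D_i F(\z)$. Taking $a' = 0$ in (\ref{rel 3}) gives $\beta'(D_i F(\z)) = \beta(u^+) = 0$. Taking $a'$ to be a non-zero root of $z_i$ then gives $\beta'(D_i F(\z)/(\tau - a')) = 0$. Hence $\z \in \Sigma_m(F, \{0\}; \beta')$, and $\x^- \in \Sigma_{j-1}(\alpha^-)$ as before.
\end{proof}

When the degree is small compared with $p$, we can prove Proposition \ref{prop dim} with no loss.

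\begin{lem}
\label{lem block}
Let $F \in \Bbbk[\x]$ be a form of degree $d$, take $H = 0$, and let $p > dm$. If $Z \subseteq P_{dm}^*$ is closed and irreducible, then for any $\Phi$ a general $\alpha \in Z$ satisfies
$$
c_m(F, \Phi; \alpha) \geq \frac{\cT(F)}{d} \, \dim Z.
$$
\end{lem}

\begin{proof}
We first note that, for any $l \geq 0$ and any $\Phi$,
\begin{equation}
\label{generic}
c_l(F, \Phi; \alpha) \geq (l+1) \cT(F) \quad \text{for general } \alpha \in P_{dl}^*.
\end{equation}
This is clear for $l = 0$. To pass from $l-1$ to $l$, apply Lemma \ref{lem degen}(i) to the point $(\alpha^-, 0, \ldots, 0, \epsilon^{-d})$ with $\alpha^-$ general.

We may assume that $\dim Z \geq 1$. Put $l = \lceil (\dim Z)/d \rceil - 1$, so that $dl + 1 \leq \dim Z$ and $l \leq m$. Let $E \subseteq P_{dm}$ be the annihilator of the tangent space at a smooth point of $Z$. Then $\dim E \leq d(m-l)$. The space $E$ has a basis of monic polynomials whose degrees are distinct and less than $p$. The Wronskian of this basis is non-zero, because its leading coefficient is the Vandermonde determinant of the degrees. Choose $\theta$ at which the Wronskian does not vanish. No non-zero element of $E$ vanishes to order $\dim E$ or more at $\theta$, so
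$$
E \cap (t - \theta)^{d(m-l)} P_{dl} = 0.
$$
The map $\sharp$ takes $(t - \theta)^{d(m-l)} P_{dl}$ to $P_{dl}$. Therefore the restriction map $Z^{\sharp} \rightarrow P_{dl}^*$ has surjective differential at a smooth point, and it is dominant. Since $F^{\sharp} = F$, Lemma \ref{lem basic} and (\ref{generic}) give $c_m(F, \Phi; \alpha) \geq (l+1) \cT(F)$ for general $\alpha \in Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop dim}]
By Lemmas \ref{lem special} and \ref{lem basic}, we may move a suitable point to infinity and assume that $\cT(F) \geq \cT(f)$. We may also assume that $N \geq 2m+2$, since otherwise $\dim W = O(1)$.

Let $W_s$ be the closure of the image of $W$ in $P_s^*$. Put $\sigma(k) = \dim W_{dk+H}$, and let $\gamma(k)$ be the general value of $c_k$ on $W_{dk+H}$. Both functions are non-negative and non-decreasing. We claim that
\begin{equation}
\label{recursion}
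\gamma(k) - \gamma(k-m-2) \geq \frac{\cT(f)}{d} \big( \sigma(k) - \sigma(k-m) \big) \qquad (m+2 \leq k \leq N).
\end{equation}

Put $j = k - m - 1$ and $M_0 = dj + H$, and let $\alpha^-$ be a general point of $W_{M_0}$. Let $Y \subseteq \mathbb{A}^{d(m+1)}$ and $Y' \subseteq \mathbb{A}^{d-1}$ be the fibres of $W_{dk+H}$ and of $W_{M_0+d-1}$ above $\alpha^-$. Then
$$
c_{j-1}(\alpha^-) = \gamma(k-m-2), \qquad \dim Y - \dim Y' \geq \sigma(k) - \sigma(k-m).
$$
Let $\mathcal{Y}$ be the closure of
$$
\big\{ \big( (\epsilon^s y_s)_{1 \leq s \leq d(m+1)}, \, \epsilon \big) : y \in Y, \ \epsilon \neq 0 \big\},
$$
and let $Y_{\infty}$ be its fibre at $\epsilon = 0$. Every component of $\mathcal{Y}$ contains the origin, and none lies in the hyperplane $\epsilon = 0$. Hence $\dim Y_{\infty} = \dim Y$. Define $Y'_{\infty}$ in the same way, and let $Z$ be the closure of the projection of $Y_{\infty}$ to the last $dm+1$ coordinates. Since $Y_{\infty} \subseteq Y'_{\infty} \times Z$, we have $\dim Z \geq \dim Y - \dim Y'$. Applying Lemma \ref{lem block} to a largest component of $Z$, we find $\beta \in Y_{\infty}$ whose projection $\beta'$ satisfies
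$$
c_m(F, \{0\}; \beta') \geq \frac{\cT(f)}{d} \big( \sigma(k) - \sigma(k-m) \big).
$$

Take a curve in $\mathcal{Y}$ through $(\beta, 0)$ on which $\epsilon$ is not constant. A formal branch of it gives $y \in Y(\mathbb{K})$ and $0 < |\epsilon| < 1$ such that $\epsilon^s y_s$ reduces to $\beta_s$ for every $s$. Now (\ref{recursion}) follows from Lemma \ref{lem degen}(ii), applied to $(\alpha^-, y) \in W_{dk+H}(\mathbb{K})$.

Summing (\ref{recursion}) over $k$, we obtain
$$
(m+2) \gamma(N) \geq \frac{\cT(f)}{d} \, m \big( \sigma(N-m+1) - \sigma(m+1) \big).
$$
Here $\sigma(N-m+1) \geq \dim W - dm$ and $\sigma(m+1) \leq d(m+1) + H + 1$, and the proposition follows.
\end{proof}

\section{Technical Estimates}
\label{sec tech}

From now on $f$ is defined over $\F_q[t]$, $p > d$ and $\Phi = \emptyset$. We work over all the fields $\F_Q$ with $Q = q^{\nu}$. We write $\psi_Q = \psi \circ \operatorname{Tr}_{\F_Q/\F_q}$, and $\Lambda_Q$ for the von Mangoldt function of $\F_Q[t]$. We shall use the following known results.

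\begin{thm}[Bombieri \cite{Bo}]
\label{thm Bombieri}
Let $G$ be a polynomial of degree at most $\Delta$ in $L$ variables over $\F_q$. There are at most $(4\Delta + 5)^L$ complex numbers $\lambda_j$, and signs, such that $\sum_{\x \in \F_Q^L} \psi_Q(G(\x)) = \sum_j \pm \lambda_j^{\nu}$ for all $\nu \geq 1$.
\end{thm}

\begin{thm}[Katz {\cite[Theorem 12]{K2}}]
\label{thm Betti}
Let $V \subseteq \mathbb{A}^L$ be defined over $\overline{\F}_q$ by the vanishing of some polynomials and the non-vanishing of others. Let $\mathcal{L}$ be a tensor product of Kummer sheaves attached to the latter. Then $\sum_i \dim H_c^i(V, \mathcal{L})$ is bounded in terms of $L$ and the number and degrees of the polynomials.
\end{thm}

\begin{thm}[Katz \cite{K1}; for the constant see {\cite[Section 2]{HL1}}]
\label{thm Katz}
Let $Q \geq 4d^2$. Let $G$ be a polynomial of degree at most $d$ in $L$ variables over $\F_Q$, with degree $d$ part $G_d$. Then
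$$
\Big| \sum_{\x \in \F_Q^L} \psi_Q(G(\x)) \Big| \leq 2 d^L Q^{(L + \dim V_{G_d}^*)/2}.
$$
\end{thm}

We need a version of the last estimate for prime variables. Its proof is a Lefschetz argument of the kind used by C. Hooley and N. M. Katz \cite{Ho}, carried out on the space of roots.

\begin{prop}
\label{prop sum}
Let $\alpha \in P_M^*(\F_Q)$. Let $G$ be a polynomial function on $P_N^n$ over $\F_Q$, of degree at most $d$, whose degree $d$ part is $\alpha(f(\x))$. Then
$$
\sum_{\x} \Lambda_Q(\x) \psi_Q(G(\x)) \ll_{n,d,N} Q^{n(N+1) + 1 - c_N(\alpha)/2}.
$$
\end{prop}

\begin{proof}
Put $L = n(N+1)$ and $s = \dim \Sigma_N(\alpha)$. The bound is trivial if $c_N(\alpha) = 0$. So we may assume that $\alpha(f(\x))$ is not identically zero.

\subsection*{Step 1: The space of roots}
We view a point of $(\mathbb{P}^1)^{nN}$ as an array of non-zero elements $l_{ij} \in P_1$, each taken up to scaling. Let $\mathcal{E}_i$ be the line bundle whose fibre is the line in $P_N$ spanned by $l_{i1} \cdots l_{iN}$. Let $\mathcal{P}$ be the bundle of lines in $\mathcal{O} \oplus \mathcal{E}_1 \oplus \cdots \oplus \mathcal{E}_n$. It is smooth and projective of dimension $L$, and it has a natural surjection
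$$
\rho : \mathcal{P} \rightarrow \mathbb{P}^L = \{ [x_0 : \x] : x_0 \in \mathbb{A}^1, \ \x \in P_N^n \}.
$$
The divisors $\{x_i = 0\}$ for $0 \leq i \leq n$, together with the divisors $\{ \deg l_{ij} = 0 \}$, form a divisor $\mathcal{D}$ with normal crossings. Its complement is $\mathcal{U} \cong \mathbb{G}_m^n \times \mathbb{A}^{nN}$. On $\mathcal{U}$ the map $\rho$ is given by $x_0 = 1$ and $x_i = \kappa_i \prod_j (t - a_{ij})$, so it is quasi-finite there.

All these objects are invariant under permuting the indices $j$. We give them the $\F_Q$-structure in which Frobenius is twisted by an $N$-cycle. Then $\mathcal{U}(\F_Q) = (\F_Q^{\times})^n \times \F_{Q^N}^n$, and $x_i$ is $\kappa_i$ times the characteristic polynomial of an element of $\F_{Q^N}$. A monic $x$ of degree $N$ is the characteristic polynomial of exactly $\Lambda_Q(x)$ elements.

Fix $v \in \F_Q$, and let $Z \subseteq \mathbb{P}^L$ be the hypersurface $x_0^d (G(\x/x_0) - v) = 0$. Put $\widetilde{Z} = \rho^{-1}(Z)$. Let $\Xi \subseteq \widetilde{Z}$ be the closed set of points at which local equations for $\widetilde{Z}$ and for the components of $\mathcal{D}$ through the point have linearly dependent differentials.

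Consider a point of $\Xi$ with $x_0 = 0$. Rescaling one $x_i$, or moving one of its finite roots, keeps us in the same stratum of $\mathcal{D}$. So the derivatives of $\alpha(f(\x))$ in these directions vanish, which means that $\x \in \Sigma_N(\alpha)$. The projective set $\rho(\Xi)$ therefore meets the hyperplane $x_0 = 0$ in dimension at most $s-1$. Hence
\begin{equation}
\label{dim Xi}
\dim \rho(\Xi) \leq s.
\end{equation}

\subsection*{Step 2: Comparison of cohomology}
Let $\chi$ be a character of $(\F_Q^{\times})^n$, and let $\mathcal{L}$ be the Kummer sheaf on $\mathcal{U}$ with trace function $\chi(\kappa_1, \ldots, \kappa_n)$. Let $\mathcal{F}$ be its extension by zero to $\mathcal{P}$, and put $\mathcal{K} = R\rho_* \mathcal{F}[L]$. Since $\rho$ is quasi-finite on $\mathcal{U}$, this is a sheaf placed in degree $-L$. So $\mathcal{K} \in {}^p\!D^{\leq 0}$ for the perverse $t$-structure \cite{BBD}.

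Let $\iota$ and $\tilde{\iota}$ be the inclusions of $Z$ and $\widetilde{Z}$. The class of the Cartier divisor $\widetilde{Z}$ gives a map $\tilde{\iota}^* \mathcal{F}(-1)[-2] \rightarrow \tilde{\iota}^! \mathcal{F}$. Near a point of $\widetilde{Z} \setminus \Xi$, the local equations of the components of $\mathcal{D}$ define a map to an affine space over which $(\mathcal{P}, \widetilde{Z})$ is a smooth pair. Each $\kappa_i$ is a unit times a Laurent monomial in these equations, so $\mathcal{F}$ is \'{e}tale locally pulled back from that affine space. By relative purity \cite[XVI, Th\'{e}or\`{e}me 3.7]{SGA}, our map is an isomorphism outside $\Xi$. Pushing forward by the proper map $\rho$, we get a triangle
$$
\iota^* \mathcal{K}(-1)[-2] \rightarrow \iota^! \mathcal{K} \rightarrow \mathcal{C}
$$
in which $\mathcal{C}$ is supported on $\rho(\Xi)$.

The complement of $Z$ is affine. By Artin's theorem \cite[Th\'{e}or\`{e}me 4.1.1]{BBD}, we have $\iota^! \mathcal{K} \in {}^p\!D^{\leq 1}$, and $H^k(Z, \iota^! \mathcal{K}) \rightarrow H^k(\mathbb{P}^L, \mathcal{K})$ is an isomorphism for $k \geq 2$. Since $\iota^* \mathcal{K} \in {}^p\!D^{\leq 0}$, it follows that $\mathcal{C} \in {}^p\!D^{\leq 1}$. By (\ref{dim Xi}), the support of $\mathcal{H}^j(\mathcal{C})$ thus has dimension at most $\min(s, 1-j)$. Hence $H^k(Z, \mathcal{C}) = 0$ for $k \geq s+2$. We conclude that there are Frobenius equivariant isomorphisms
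\begin{equation}
\label{gysin}
H_c^{i-2}(\mathcal{U} \cap \widetilde{Z}, \mathcal{L})(-1) \cong H_c^i(\mathcal{U}, \mathcal{L}) \qquad (i \geq L + s + 3).
\end{equation}

\subsection*{Step 3: Counting}
For every $i$, both groups in (\ref{gysin}) have weights at most $i$, by P. Deligne \cite{D}. Their dimensions are $O_{n,d,N}(1)$ by Theorem \ref{thm Betti}. The trace formula therefore gives
$$
Q \sum_{(\mathcal{U} \cap \widetilde{Z})(\F_Q)} \chi(\kappa) - \sum_{\mathcal{U}(\F_Q)} \chi(\kappa) \ll Q^{(L+s)/2 + 1}.
$$
Averaging over $\chi$ picks out $\kappa_1 = \cdots = \kappa_n = 1$, and so
$$
\sum_{G(\x) = v} \Lambda_Q(\x) = Q^{nN - 1} + O\big( Q^{(L+s)/2} \big).
$$
We multiply by $\psi_Q(v)$ and sum over $v$. Since $s = L - c_N(\alpha)$, this gives the result.
\end{proof}

The dependence on $N$ in Proposition \ref{prop sum} is too poor for use with $Q = q$. The next two lemmas get around this. We say that a sequence $(E_{\nu})_{\nu \geq 1}$ has \emph{length at most $A$} if $E_{\nu} = \sum_j \pm \lambda_j^{\nu}$, with at most $A$ terms, where the signs and the complex numbers $\lambda_j$ do not depend on $\nu$.

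\begin{lem}
\label{lem length}
If $(E_{\nu})$ has length at most $A$ and $E_{\nu} = O(R^{\nu})$, with any implicit constant, then $|E_1| \leq AR$.
\end{lem}

\begin{proof}
Cancel any equal terms of opposite sign. Each remaining non-zero $\lambda_j$ gives a pole of $\sum_{\nu} E_{\nu} X^{\nu}$ at $X = 1/\lambda_j$. The series converges for $|X| < 1/R$, so $|\lambda_j| \leq R$.
\end{proof}

\begin{lem}
\label{lem complexity}
Let $X$ be an affine variety over $\F_q$, given by at most $AN$ equations of degree at most $2$ in at most $AN$ variables. Let $G$ be a polynomial over $\F_q$, of degree at most $d+1$, in these variables and the coordinates of $P_N^n$. Then the sequence
$$
\sum_{\xi \in X(\F_Q)} \sum_{\x} \Lambda_Q(\x) \psi_Q(G(\xi, \x)) \qquad (Q = q^{\nu})
$$
has length at most $C^N$, where $C$ depends only on $A$, $n$ and $d$.
\end{lem}

\begin{proof}
We write $\Lambda_Q(x_i) = \sum_{u_i v_i = x_i} \mu(u_i) \deg v_i$, with $u_i$ and $v_i$ monic, and fix the degrees of the $u_i$. There are $(N+1)^n$ choices, each with an integer weight at most $N^n$, so it suffices to treat one of them.

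To express $\mu$ in bounded degree we use a Gauss sum version of Pellet's formula. Let $\mathfrak{g} = \sum_{z \in \F_q} \psi(z^2)$, which is non-zero because $p$ is odd. By the Hasse-Davenport relation, the corresponding sum over $\F_{q^k}$ is $-(-\mathfrak{g})^k$. So if $u \in \F_Q[t]$ is monic and squarefree of degree $j$, the Chinese remainder theorem gives
$$
\mu(u) = (-\mathfrak{g})^{-j\nu} \sum_{\deg z < j} \psi_Q( \operatorname{tr}(z^2) ),
$$
where $\operatorname{tr}$ is the trace from $\F_Q[t]/(u)$ to $\F_Q$. By Euler's formula, $\operatorname{tr}(z^2)$ is the coefficient of $t^{j-1}$ in $y_2$, where $y_1$ and $y_2$ are determined by
$$
u' z^2 = y_1 u + y_2, \qquad \deg y_1 \leq 2j, \ \deg y_2 < j.
$$
Moreover the equation
$$
y_3 u' + y_4 u = 1, \qquad \deg y_3 < j, \ \deg y_4 \leq j,
$$
has one solution if $u$ is squarefree, and none otherwise.

Our sum is thus a $\nu$-th power times an exponential sum over a variety given by $O(N)$ equations of degree at most $3$ in $O(N)$ variables. We detect each equation $E = 0$ by $Q^{-1} \sum_{y \in \F_Q} \psi_Q(yE)$, and apply Theorem \ref{thm Bombieri} with $\Delta = \max(4, d+1)$.
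\end{proof}

\section{Hardy-Littlewood Circle Method: Minor Arcs}
\label{sec minor}

In the rest of the paper we assume the hypotheses of Theorem \ref{main}, and we may take $N$ to be large. The letter $C$ denotes constants which depend only on $n$ and $d$. A term $O(1)$ in an exponent depends only on $n$, $d$ and $H$. We put $m = 4d+1$ in case (i) and $m = 1$ in case (ii), and we set $\omega = m/(m+2)$. In both cases $p > dm$ and
\begin{equation}
\label{margin}
\frac{\cT(f)}{2} - \frac{d}{\omega} \geq \frac{1}{8d+2} \geq \frac{1}{9d}.
\end{equation}

Let $r = \lfloor N/12 \rfloor$. For monic $g$ with $\deg g \leq r$, and $a$ coprime to $g$ with $\deg a < \deg g$, we define the \emph{major arc}
$$
\mathfrak{M}_{a,g} = \{ \alpha \in \mathbb{T} : |\alpha - a/g| < q^{r-M-1} \}.
$$
These sets are disjoint. We write $\mathfrak{M}$ for their union, and $\mathfrak{m} = \mathbb{T} \setminus \mathfrak{M}$ for the \emph{minor arcs}.

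\begin{prop}
\label{prop minor}
We have
$$
\int_{\mathfrak{m}} T(\alpha) \, d\alpha \ll C^N q^{(n-d)N - N/(324 d^2)}.
$$
\end{prop}

\begin{proof}
The series $\alpha = \sum_{s \geq 0} \alpha_s t^{-s-1}$ defines the functional $t^s \mapsto \alpha_s$ on $P_M$, and $e(\alpha y) = \psi(\alpha(y))$ for $y \in P_M$. Both $T(\alpha)$ and membership of $\mathfrak{M}_{a,g}$ depend only on this functional. We make the same definitions over $\F_Q$, with the same $b$, $w$, $N$ and $r$. This gives sums $T_Q(\alpha)$ and sets $\mathfrak{m}_Q \subseteq P_M^*(\F_Q)$. Put
$$
E_{\nu} = Q^{-M-1} \sum_{\alpha \in \mathfrak{m}_Q} T_Q(\alpha),
$$
so that the integral to be estimated is $E_1$.

\subsection*{Step 1: A lower bound for $c_N(\alpha)$}
We apply Lemma \ref{lem weyl} with $j = \lfloor (r - 3H)/(3d) \rfloor$, so that $3\ell \leq r$. Suppose that $\alpha \in P_M^*(\F_Q)$ satisfies the second alternative. The conditions on $u$ are linear, so we may take $u \in \F_Q[t]$. The fractional part of $u\alpha$ then has absolute value less than $Q^{3\ell - M - 1}$, and so $\alpha$ lies on a major arc. Therefore every $\alpha \in \mathfrak{m}_Q$ satisfies
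$$
c_N(\alpha) \geq \gamma_0, \qquad \text{where } \gamma_0 = (j+1) \cT(f) \geq \frac{\cT(f) N}{36 d} - O(1).
$$

\subsection*{Step 2: The estimate for large $Q$}
Put $\lambda = d/(\omega \cT(f))$, which is less than $1/2$ by (\ref{margin}). By Proposition \ref{prop dim}, the closed set $\{ c_N \leq \gamma \}$ has dimension at most $\lambda \gamma + O(1)$. It therefore has $\ll Q^{\lambda \gamma + O(1)}$ points over $\F_Q$. In this step the constants in $\ll$ may depend on everything except $\nu$. Proposition \ref{prop sum} now gives
$$
E_{\nu} \ll Q^{(n-d)N + O(1)} \sum_{\gamma \geq \gamma_0} Q^{-(1/2 - \lambda) \gamma} \ll Q^{(n-d)N - N/(324 d^2) + O(1)},
$$
where we used (\ref{margin}) once more.

\subsection*{Step 3: Descent to $Q = q$}
By Lemma \ref{lem complexity}, the sum of $T_Q(\alpha)$ over all of $P_M^*(\F_Q)$ has length at most $C^N$. Now fix $k \leq r$. The points $\alpha$ of the major arcs with $\deg g = k$ correspond bijectively to the tuples $(\alpha, g, a, y, z)$ in which $g$ is monic of degree $k$, $\deg a < k$, $\deg y < k$, $\deg z \leq k$, and
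$$
ay + gz = 1, \qquad \Big| g \sum_{s \leq M} \alpha_s t^{-s-1} - a \Big| < Q^{k + r - M - 1}.
$$
These conditions amount to $O_d(N)$ equations of degree at most $2$. So the sum over these $\alpha$ also has length at most $C^N$. Subtracting, and enlarging $C$, we see that $(E_{\nu})$ has length at most $C^N$. The proposition follows from Step 2 and Lemma \ref{lem length}.
\end{proof}

The same method removes the prime powers from (\ref{orthogonality}).

\begin{lem}
\label{lem powers}
We have
$$
\sum_{b(\x) = w} \Lambda(\x) = N^n \mathcal{M}_b(N;w) + O\big( C^N q^{(n-d)N - N/(m+2)} \big).
$$
\end{lem}

\begin{proof}
It suffices to bound the terms in which a given variable, say $x_1$, is a prime power but not a prime. The sum of $\Lambda(x_1)$ over such $x_1$ is at most $2q^{N/2}$.

For fixed $x_1$ we have an equation in $n-1$ variables. Its leading form $f|_{x_1 = 0}$ has toric rank at least $\cT(f) - 1$, by Lemma \ref{lem rank}. Suppose that, for this form, the set $\{ c_N \leq \gamma \}$ has dimension $D \geq 0$. Proposition \ref{prop dim} gives $\gamma \geq \omega (\cT(f) - 1) D/d - O(1)$. Since $\omega \cT(f) > 2d$ and $D \leq M+1$, it follows that
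$$
D - \frac{\gamma}{2} \leq \frac{\omega D}{2d} + O(1) \leq \frac{\omega N}{2} + O(1).
$$
We now repeat Steps 2 and 3 above, summing over all $\alpha$. This shows that the weighted number of solutions $x_2, \ldots, x_n$ is $\ll C^N q^{(n-1-d)N + \omega N/2}$, uniformly in $x_1$ and $w$. As $(1 - \omega)/2 = 1/(m+2)$, the lemma follows.
\end{proof}

\section{Hardy-Littlewood Circle Method: Major Arcs}
\label{sec major}

Let $\mathbb{U}_g$ be the group of units of $\F_q[t]/(g)$, and let $\phi(g)$ be its order. We put
$$
\widetilde{S}_{a,g} = \sum_{\mathbf{k} \in \mathbb{U}_g^n} e\Big( \frac{a (b(\mathbf{k}) - w)}{g} \Big), \qquad B(g) = \frac{1}{\phi(g)^n} \sum_{a \in \mathbb{U}_g} \widetilde{S}_{a,g},
$$
and, for $\eta, \xi \in K_{\infty}$,
$$
\mathcal{I}(\eta; \xi) = \int_{(1 + \mathbb{T})^n} e\big( \eta (f(\mathbf{u}) - \xi) \big) \, d\mathbf{u}.
$$
The singular series and the singular integral are
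\begin{equation}
\label{def S J}
\mathfrak{S}(w) = \sum_{g \text{ monic}} B(g), \qquad \mathfrak{J}(\xi) = \int_{K_{\infty}} \mathcal{I}(\eta; \xi) \, d\eta.
\end{equation}

\begin{lem}
\label{lem major}
With $\xi = w/t^{dN}$, we have
$$
\int_{\mathfrak{M}} T(\alpha) \, d\alpha = q^{(n-d)N} \Big( \sum_{\deg g \leq r} B(g) \int_{|\eta| < q^{r-H-1}} \mathcal{I}(\eta; \xi) \, d\eta + O(N q^{-N/12}) \Big).
$$
\end{lem}

\begin{proof}
Let $\alpha = a/g + \beta \in \mathfrak{M}_{a,g}$. We divide the monic polynomials of degree $N$ into at most $q^{2r}$ classes, according to their residue modulo $g$ and the $r$ coefficients which follow the leading one. By Weil's Riemann hypothesis (see \cite{Hs}), the sum of $\Lambda$ over a class coprime to $g$ is
$$
\frac{q^{N-r}}{\phi(g)} + O(N q^{N/2}).
$$
The other classes contribute at most $r$ in total.

Since $|\beta| \leq q^{r-M-2}$ and $\deg (b(\x) - f(\x)) \leq M - N$, we have
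$$
e\big( \beta (b(\x) - w) \big) = e\big( t^{dN} \beta (f(\mathbf{u}) - \xi) \big) \quad \text{for all } \mathbf{u} \in t^{-N} \x + t^{-r} \mathbb{T}^n.
$$
Hence the exponential in $T(\alpha)$ depends only on the classes of the $x_i$, and
$$
T(\alpha) = q^{nN} \Big( \frac{\widetilde{S}_{a,g}}{\phi(g)^n} \, \mathcal{I}(t^{dN} \beta; \xi) + O(N q^{2r - N/2}) \Big).
$$
The measure of $\mathfrak{M}$ is $O(q^{3r - M})$, and $5r - N/2 \leq -N/12$. The lemma follows on integrating.
\end{proof}

\subsection{Singular Series}
One estimate serves for all the places of $\F_q(t)$, so we treat the singular integral here as well.

\begin{lem}
\label{lem local}
Let $b^* \in \F_Q[[\varpi]][\x]$ have degree $d$. Suppose that the coefficients of its leading form $f^*$ are polynomials in $\varpi$ of degree at most $H$, and that $\cT(f^*) > 2d$. Put $H^* = 0$ if $\cT(f^*|_{\varpi = 0}) > 2d$, and $H^* = H$ otherwise. Let $R = \F_Q[\varpi]/(\varpi^k)$, and let $\lambda : R \rightarrow \F_Q$ be linear with $\lambda(\varpi^{k-1}) \neq 0$. Then for every affine $\F_Q$-subspace $A \subseteq R^n$ we have
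$$
\Big| \sum_{\x \in A} \psi_Q\big( \lambda(b^*(\x)) \big) \Big| \leq 2 d^{nk} Q^{nk - (d + 1/2) j}, \qquad j = \max\Big( 0, \Big\lceil \frac{k - H^*}{d-1} \Big\rceil \Big).
$$
\end{lem}

\begin{proof}
The pairing $\lambda(yz)$ on $R$ is perfect. So the singular locus of the form $\lambda(f^*(\x))$ is the cone $X$ on which every $\partial_i f^*(\x)$ vanishes modulo $\varpi^k$. Restricting the form to a subspace of codimension $c$ raises the dimension of its singular locus by at most $c$. By Theorem \ref{thm Katz}, it therefore suffices to show that $\operatorname{codim} X \geq (2d+1) j$.

The substitution $\varpi \mapsto \epsilon \varpi$ does not change $\dim X$ when $\epsilon \neq 0$. If $H^* = 0$, then by (C2) we may let $\epsilon = 0$ and replace $f^*$ by $f^*|_{\varpi=0}$. So in both cases we may assume that the coefficients of $f^*$ have degree at most $H^*$.

Now let $j \geq 1$, and let $\x \in X$ have entries of degree less than $j$. The polynomials $\partial_i f^*(\x)$ have degree at most $(d-1)(j-1) + H^* < k$, so they vanish. The required bound follows from (C1) and Lemma \ref{lem special}.
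\end{proof}

\begin{lem}
\label{lem converge}
Uniformly in $w$ and $\xi$, we have
$$
\sum_{g \text{ monic}} |g|^{1/(4d)} |B(g)| \ll 1, \qquad \int_{K_{\infty}} (1 + |\eta|)^{1/(4d)} |\mathcal{I}(\eta; \xi)| \, d\eta \ll 1.
$$
\end{lem}

\begin{proof}
Let $\pi$ be a prime and $Q = |\pi|$. We identify $\F_q[t]/(\pi^k)$ with $\F_Q[\varpi]/(\varpi^k)$ by $t \mapsto \theta + \varpi$, where $\theta$ is a root of $\pi$. For $\pi \nmid a$, the character $y \mapsto e(ay/\pi^k)$ is $\psi_Q \circ \lambda$ with $\lambda$ as in Lemma \ref{lem local}. By inclusion-exclusion, $\widetilde{S}_{a,\pi^k}$ is a signed sum of $2^n$ sums over subspaces. Since $\phi(\pi^k) \geq Q^k/2$, we get
$$
|B(\pi^k)| \leq 2 \cdot 4^n d^{nk} Q^{k - (d + 1/2) j}.
$$
We have $k \leq (d-1) j + H^*$, and we may assume that $q \geq d^{8nd}$. Hence
\begin{equation}
\label{local bound}
Q^{k/(4d)} |B(\pi^k)| \leq 2 \cdot 4^n Q^{3H^* - 9j/8}.
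\end{equation}
The sum of the right hand side over $k$ converges for every $\pi$. By Lemma \ref{lem special} we have $H^* = 0$ for all but finitely many $\pi$, and then the sum is $O_{n,d}(|\pi|^{-9/8})$. The function $B$ is multiplicative by the Chinese remainder theorem, so the first bound follows.

For the second we take $\varpi = 1/t$ and $b^* = t^{-H} f$. If $|t^H \eta| = q^{k-2}$ with $k \geq 1$, then the character $y \mapsto e(t^H \eta y)$ of $\F_q[[\varpi]]$ is again $\psi \circ \lambda$ with $\lambda$ as in Lemma \ref{lem local}. Hence $\mathcal{I}(\eta; \xi) \ll d^{nk} q^{-(d + 1/2) j}$. The set of such $\eta$ has measure at most $q^k$, and we sum over $k$ as before.
\end{proof}

Thus $\mathfrak{S}$ and $\mathfrak{J}$ converge absolutely and are bounded, and the truncations in Lemma \ref{lem major} differ from them by $O(q^{-r/(4d)})$.

Let $\nu_k(\pi)$ be the number of solutions of $b(\x) \equiv w \pmod{\pi^k}$ in $\mathbb{U}_{\pi^k}^n$. By orthogonality, $\mathfrak{S}(w)$ is the absolutely convergent product of the factors
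$$
1 + \sum_{k \geq 1} B(\pi^k) = \lim_{k \rightarrow \infty} \frac{|\pi|^k \nu_k(\pi)}{\phi(\pi^k)^n},
$$
and similarly
$$
\mathfrak{J}(\xi) = \lim_{k \rightarrow \infty} q^k \operatorname{meas} \{ \mathbf{u} \in (1 + \mathbb{T})^n : |f(\mathbf{u}) - \xi| < q^{-k} \}.
$$
By Hensel's lemma, each of these limits is positive when the corresponding equation has a non-singular solution of the kind described after Theorem \ref{main}. If $f$ has coefficients in $\F_q$, then $H^* = 0$ for every $\pi$. In that case (\ref{local bound}) gives $\mathfrak{S}(w) = 1 + O_{n,d}(q^{-1/8})$, which is at least $1/2$ for large $q$.

Finally, we take $q_0$ so large that in addition $C \leq q_0^{1/(648 d^2)}$. Combining (\ref{orthogonality}) with Proposition \ref{prop minor} and Lemmas \ref{lem powers}, \ref{lem major} and \ref{lem converge}, we obtain Theorem \ref{main} with $\delta = 1/(648 d^2)$.

\end{document}
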